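\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title[Finite index subgroups of hyperbolic groups]{Conjugacy separability and finite index subgroups of hyperbolic groups}
\author{Claude}
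\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, within the class of Gromov hyperbolic groups, conjugacy separability passes neither to subgroups nor to overgroups of finite index. More precisely, for every $m\ge 2$ we construct hyperbolic groups $S\lhd T\lhd U$, each of index $m$ in the next, of which only $T$ is conjugacy separable. The examples are built from graph wreath products over arithmetic lattices in $\SU(2,1)$. The necessary finite quotients come from theta series, and the obstruction comes from the Galois action on the \'etale fundamental groupoid of a ball quotient.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about an infinite group is how much of it can be seen in its finite quotients. The group is \emph{residually finite} if these quotients distinguish its elements, and \emph{conjugacy separable} if they distinguish its conjugacy classes. It is \emph{hereditarily conjugacy separable} if all of its finite index subgroups are conjugacy separable.

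Residual finiteness depends only on the commensurability class of a group. Conjugacy separability, like the solvability of the conjugacy problem \cite{CM}, does not. A.~Goryaga \cite{Gor} showed that it can be lost in a finite extension, and S.~Chagas and P.~Zalesskii \cite{CZ} showed that it can be lost in a subgroup of finite index. Finitely presented examples were found by A.~Martino and A.~Minasyan \cite{MM} for subgroups, and by Minasyan \cite{Min-fibre} for extensions. They are obtained from fibre products, and so they contain $\Z\times\Z$.

Hyperbolic groups play the well-behaved role in these constructions, and the known results about them have been positive. Minasyan and Zalesskii \cite{MZ}, building on \cite{Min-RAAG}, proved that virtually compact special hyperbolic groups are hereditarily conjugacy separable. By I.~Agol's theorem \cite{Agol}, this covers all cubulated hyperbolic groups. The question whether every hyperbolic group is conjugacy separable is recorded in \cite{MM,Min-fibre}. A hyperbolic group that is not even residually finite has recently been announced in \cite{OAI}, but no such group can be commensurable with a conjugacy separable one. So it has remained possible that hyperbolicity rules out the behaviour discovered in \cite{MM}. Our main result shows that it does not, in either direction and for any index.

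\begin{thm}\label{thm:main}
For every integer $m\ge 2$ there are hyperbolic groups $S\lhd T\lhd U$, with $|U:T|=|T:S|=m$, such that
\begin{itemize}
\item $T$ is conjugacy separable;
\item neither $S$ nor any of its finite index subgroups is conjugacy separable;
\item $U$ is not conjugacy separable.
\end{itemize}
\end{thm}

Thus a conjugacy separable hyperbolic group need not be hereditarily conjugacy separable, even virtually. Being residually finite and hyperbolic, $S$ has a torsion-free subgroup of finite index. Hence the word ``hereditarily'' cannot be deleted from \cite[Prop.~4.1]{MM}, which says that torsion-free separable subgroups of hereditarily conjugacy separable hyperbolic groups are conjugacy separable. Our group $T$ has torsion, and we do not know whether this can be avoided. The proof does not use \cite{OAI}.

Because of \cite{MZ}, the construction has to start outside the class of virtually special groups. We start with the cocompact congruence lattices $\Gamma(M)\le\SU(2,1)$ defined in Section~\ref{sec:prelim}. The first ingredient is

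\begin{thm}\label{thm:lattice}
The group $\Gamma(M)$ is conjugacy separable for every $M\ge 3$.
\end{thm}

This is proved in Sections \ref{sec:periods} and \ref{sec:lattice}. We use the cohomology classes that D.~Kazhdan \cite{Kaz} obtained from the Weil representation, and compute the second moment of their periods along closed geodesics. The use of a $p$-adic Diophantine argument to control such an average is in the spirit of D.~Rohrlich's work \cite{Roh}.

In Section~\ref{sec:wreath} we let $\Gamma(M)$ act on a graph $\cG$ whose vertices correspond to complex geodesics, and form the graph wreath product $G$, in the sense of P.~Kropholler and Martino \cite{KM}, of $\Z/p\Z$ by $\Gamma(M)$. Residual finiteness of graph wreath products was characterized by A.~Needham \cite{Nee}. We give conditions on $\cG$ under which $G$ is hyperbolic and conjugacy separable.

By \cite{Min-RAAG}, hereditary conjugacy separability also requires centralizers to be dense in the corresponding centralizers of the profinite completion. In Section~\ref{sec:galois} we choose $\cG$ so that this fails. We take a triangle formed by three complex geodesics and apply a Galois automorphism to its sides. The result is a closed triangle of profinite paths which, by a theorem of G.~Faltings, is not a triangle of ordinary paths. It gives two vertices of $\cG$ that have no common neighbour, but acquire one in the profinite completion. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:examples}.

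\section{Preliminaries}\label{sec:prelim}

We write $\wh H$ for the profinite completion of a group $H$. Two elements of $H$ are conjugate in every finite quotient if and only if they are conjugate in $\wh H$. If $|H:K|<\infty$, we identify $\wh K$ with the closure of $K$ in $\wh H$. Conjugacy separability passes to retracts, to finite direct products, and to free products \cite{Rem,Ste}.

We will use the following case of A.~Martin's combination theorem.

\begin{thm}[\cite{Mar}]\label{thm:martin}
Let $G$ act on a piecewise hyperbolic ${\rm CAT}(-1)$ simplicial complex with a finite strict fundamental domain. Suppose that the stabilizer of each simplex is hyperbolic and is quasiconvex in the stabilizers of its faces, and that the fixed sets of infinite subgroups of $G$ have uniformly bounded diameter. Then $G$ is hyperbolic.
\end{thm}

Throughout the paper $F\subset\R$ is a totally real number field of degree $d\ge5$, $E:=F(i)\subset\C$, and $\cO$ is the ring of integers of $E$. Fix a negative algebraic integer $\vartheta\in F$ whose images under the other $d-1$ embeddings of $F$ are positive. Put
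$$V:=E^3,\qquad \Lambda:=\cO^3,\qquad \beta(x,y):=x_1\bar y_1+x_2\bar y_2+\vartheta x_3\bar y_3 .$$
Let $\SU(V)\le\GL(V)$ be the group of $E$-linear isometries of $\beta$ with determinant $1$. Let $\Gamma(M)$ be the subgroup of elements that preserve $\Lambda$ and act trivially on $\Lambda/M\Lambda$.

The set $\B$ of $\beta$-negative lines in $\C^3$ is the complex hyperbolic plane; we scale its metric to be ${\rm CAT}(-1)$. The arithmetic group $\Gamma(M)$ acts on $\B$ properly and cocompactly, so it is hyperbolic. If $M\ge3$, no root of unity other than $1$ is an eigenvalue of an element of $\Gamma(M)$. In this case $\Gamma(M)$ is torsion-free, and each non-trivial element is loxodromic, with eigenvalues of three different absolute values.

A vector $w\in\Lambda$ is \emph{positive} if $\beta(w,w)>0$. The negative lines orthogonal to such a vector form a totally geodesic disc $D_w\subset\B$, on which the stabilizer of $w$ in $\Gamma(M)$ acts cocompactly.

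The group $\wh{\Gamma(M)}$ acts on $\Lambda\otimes\wh\Z$. We call $\delta\in\wh{\Gamma(M)}$ \emph{rational} if it acts in the same way as an element of $\GL(V)$. That element then belongs to $\Gamma(M)$.

\begin{lemma}\label{lem:two}
If $\delta\in\wh{\Gamma(M)}$ sends two linearly independent vectors $w_1,w_2\in\Lambda$ into $\Lambda$, then $\delta$ is rational. An element of $\Gamma(M)$ fixing $w_1$ and $w_2$ is trivial.
\end{lemma}

\begin{proof}
Define $w_1\times w_2\in V$ by $\beta(x,w_1\times w_2)=\det(x,w_1,w_2)$ for all $x$. As $\beta$ is anisotropic over $E$, the vectors $w_1,w_2,w_1\times w_2$ form a basis of $V$. Since $\delta$ preserves $\beta$ and $\det$, we have $\delta(w_1\times w_2)=\delta w_1\times\delta w_2\in V$. Both claims follow.
\end{proof}

\section{Periods of theta distributions}\label{sec:periods}

In this section and the next two, $\Gamma:=\Gamma(M)$ with $M\ge3$. We give $V_\R:=V\otimes_\Q\R=(\C^3)^d$ and $E\otimes_\Q\R=\C^d$ the maximum norms $|\cdot|$, and write $\e(s):=e^{2\pi is}$. The form $\psi:={\rm Tr}_{E/\Q}(i\beta)$ is symplectic and is integral on $\Lambda$. For a lattice $L\subset V$, let $L^*$ be its dual with respect to $\psi$. An \emph{even lattice} will mean a lattice $L=l\Lambda$, where $l$ is a positive even integer. Then $L\subset\Lambda\subset L^*$ are $\Gamma$-invariant $\cO$-modules.

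We recall some classical facts; see \cite{Fol,Igu} and \cite[Ch.~VIII]{BW}. The Schr\"odinger representation is an irreducible family of unitary operators $\rho(x)$, $x\in V_\R$, with
$$\rho(x)\rho(y)=\e(\psi(x,y)/2)\,\rho(x+y).$$
Let $\cS$ be its space of Schwartz vectors. For $\varphi,\varphi'\in\cS$, the function $x\mapsto\langle\rho(x)\varphi,\varphi'\rangle$ is rapidly decreasing. Every continuous $\rho$-invariant sesquilinear form on $\cS$ is a multiple of the inner product. The metaplectic cover splits over $\SU(2,1)\times\SU(3)^{d-1}$, and this gives the unitary Weil representation $\omega$ of that group. It acts smoothly on $\cS$, and $\omega(\gamma)\rho(x)\omega(\gamma)^{-1}=\rho(\gamma x)$.

For a continuous linear functional $\Theta$ on $\cS$, put
$$\Theta_x:=\Theta\circ\rho(x),\qquad \gamma\Theta:=\Theta\circ\omega(\gamma)^{-1},$$
so that $\gamma(\Theta_x)=(\gamma\Theta)_{\gamma x}$. For an even lattice $L$, let $\cT_L$ be the space of all $\Theta$ with $\Theta_x=\Theta$ for every $x\in L$. This space is non-zero and finite dimensional, and, by the theta transformation formula, $\Gamma$ acts on it through a finite group. Thus both $\SU(V)$ and $\wh\Gamma$ act on $\cT:=\bigcup_L\cT_L$. If $\Theta\in\cT$ and $x\in V$, then $\Theta_x\in\cT$.

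For $0\ne\Theta\in\cT_L$ there are constants $c_\mu$, with $c_0>0$ and $|c_\mu|\le c_0$, such that for all $x\in V_\R$ and $\varphi,\varphi'\in\cS$
\begin{equation}\label{eq:fourier}
\Theta_x(\varphi)\overline{\Theta_x(\varphi')}=\sum_{\mu\in L^*}c_\mu\,\e(\psi(\mu,x))\,\langle\rho(\mu)\varphi,\varphi'\rangle .
\end{equation}
Indeed, the left side is smooth and $L$-periodic in $x$. Its $\mu$-th Fourier coefficient is a sesquilinear form in $\varphi,\varphi'$ that transforms under $\rho$ in the same way as $\langle\rho(\mu)\varphi,\varphi'\rangle$, so it is a multiple of the latter. The bound on $c_\mu$ is the Cauchy--Schwarz inequality.

The next lemma is an explicit form of the cohomology class used in \cite{Kaz} and \cite[Ch.~VIII]{BW}.

\begin{lemma}\label{lem:cocycle}
There is a map $b:\SU(V)\to\cS$ such that $b(\gamma\gamma')=b(\gamma)+\omega(\gamma)b(\gamma')$ and, for every $1\ne g\in\Gamma$, the sequence $\|b(g^k)\|^2/k$ has a positive limit.
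\end{lemma}

\begin{proof}
The representation $\omega$ is a tensor product of $d$ factors, and each $\SU(3)$ fixes the Gaussian vector in its factor. So it suffices to construct a cocycle on $\SU(2,1)$. In the Fock model \cite{KV}, the corresponding factor consists of entire functions of $\zeta_1,\zeta_2,\xi$. The monomials are orthogonal, and $\|\zeta_1^j\zeta_2^k\xi^l\|^2=j!\,k!\,l!$. The complexified Lie algebra acts through the span of the operators
$$\zeta_j\xi,\qquad \partial_{\zeta_j}\partial_\xi,\qquad \zeta_j\partial_{\zeta_k}+\delta_{jk}(\xi\partial_\xi+1),$$
where those of the third kind correspond to a maximal compact subgroup $K$. Operators of the first kind send the Laurent monomial $\xi^{-1}$ to $\zeta_j$, and the others kill it. Hence $Y\mapsto Y\xi^{-1}$ is a Lie algebra cocycle with values in $\cS$. It integrates to a cocycle $b$ on the universal cover, which vanishes on the preimage of $K$ and therefore descends to $\SU(2,1)$.

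Take $Y=\zeta_1\xi-\partial_{\zeta_1}\partial_\xi$. Both $b(\exp sY)$ and $\xi^{-1}(e^{\zeta_1\xi\tanh s}-1)$ solve the equation $f'=Yf+\zeta_1$, $f(0)=0$, in $\cS$. As $Y$ is skew-symmetric, they are equal. Thus
$$\|b(\exp sY)\|^2=\sum_{k\ge1}\frac{\tanh^{2k}s}{k}=2\log\cosh s .$$
The function $\|b\|$ is bi-$K$-invariant, and $g^k\in K\exp(s_kY)K$, where $s_k/k$ has a positive limit because $g$ is loxodromic.
\end{proof}

For $\Theta\in\cT$, the map $\gamma\mapsto\Theta(b(\gamma))$ is a homomorphism from the stabilizer of $\Theta$ to $\C$. So for $g\in\Gamma$ we can define the \emph{period}
$$P_g(\Theta):=\Theta(b(g^r))/r,$$
where $r$ is any positive integer with $g^r\Theta=\Theta$. This is a linear functional on $\cT$.

\begin{lemma}\label{lem:period}
Let $g,h\in\Gamma$ and $h=\delta g\delta^{-1}$, where $\delta\in\SU(V)$ or $\delta\in\wh\Gamma$. Then $P_h(\delta\Theta)=P_g(\Theta)$ for all $\Theta\in\cT$.
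\end{lemma}

\begin{proof}
For $\delta\in\SU(V)$, apply $\delta\Theta$ to $b(h^r)=\omega(\delta)b(g^r)+(1-\omega(h^r))b(\delta)$. For $\delta\in\wh\Gamma$, choose $\Delta\lhd\Gamma$, of finite index $r$, fixing $\Theta$. By the first case we may multiply $\delta$ on the left by an element of $\Gamma$, and so assume that $\delta\in\wh\Delta$. Then $g^r$ and $h^r$ are conjugate in $\wh\Delta$. They therefore have the same image in the finitely generated abelian group $\Delta/[\Delta,\Delta]$, and $\Theta(b(g^r))=\Theta(b(h^r))$.
\end{proof}

We will average periods over the following finite sets. Let $L$ be an even lattice, and let $N>1$ be a product of distinct primes that are congruent to $1$ modulo $4$ and do not divide $|L^*:L|$. Write $N=a\bar a$ with $a,\bar a$ coprime in $\Z[i]$, and let $\Z_N$ be the product of the rings of $\ell$-adic integers over the primes $\ell\mid N$. For $n\ge1$ put
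$$q:=N^n,\qquad L_n:=(a/\bar a)^nL,\qquad X_n:=L_n/a^nL .$$
Multiplication by $a/\bar a$ preserves $\psi$, so $\psi$ takes even values on $L_n$, and $L_n^*=(a/\bar a)^nL^*$. The coprimality assumptions give
\begin{equation}\label{eq:lattices}
|X_n|=q^{3d},\qquad L^*\cap L_n^*=a^nL^*,\qquad L^*\cap L_n=a^nL .
\end{equation}
For $\Theta\in\cT_L$ and $x\in L_n$, the functional $\Theta_x$ depends only on the image of $x$ in $X_n$. The action of $t\in\wh\Gamma$ on $X_n$, and on $L^*/qL^*$, depends only on $t$ modulo $q$. Given $\Theta,\Theta'\in\cT_L$ and $\varphi,\varphi'\in\cS$, define
$$K_n(t):=\avg_{x\in X_n}\Theta_x(\varphi)\overline{\Theta'_{tx}(\varphi')}.$$

Now fix $1\ne g\in\Gamma$ and $\delta\in\wh\Gamma$, and let $r_n$ be the order of $g$ modulo $q$. Suppose for a moment that $h:=\delta g\delta^{-1}\in\Gamma$, $g\Theta=\Theta$, $h\Theta'=\Theta'$, $\varphi=b(g)$ and $\varphi'=b(h)$. Then $P_g(\Theta_x)$ is the average of $\Theta_{g^jx}(\varphi)$ over $j\in\Z/r_n\Z$, and similarly for $h$. Therefore
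\begin{equation}\label{eq:moment}
r_n\avg_{x\in X_n}P_g(\Theta_x)\overline{P_h(\Theta'_{\delta x})}=\sum_{j\in\Z/r_n\Z}K_n(\delta g^j).
\end{equation}

We show that only the terms for which $\delta g^j$ has a good rational approximation contribute to such a sum. Since $g$ has distinct eigenvalues, there is $v_0\in\Lambda$ such that $v_0,gv_0,g^2v_0$ is a basis of $V$. For $R\ge1$, let $J_n(R)$ be the set of $j\in\Z/r_n\Z$ for which there exist $0\ne\alpha\in\cO$ and $w\in L^*$ with
\begin{equation}\label{eq:witness}
|\alpha|,|w|\le R,\qquad \alpha\,\delta g^jv_0\equiv w \pmod{qL^*}.
\end{equation}

\begin{lemma}\label{lem:tail}
For any $\Theta,\Theta',\varphi,\varphi'$ there is a constant $C$ such that, for all $R\ge1$,
$$\limsup_{n\to\infty}\sum_{j\notin J_n(R)}|K_n(\delta g^j)|\le CR^{4-d}.$$
\end{lemma}

\begin{proof}
Below, $C$ denotes various constants independent of $n$, $t$ and $R$. For $t\in\wh\Gamma$, let $H_n(t)$ be the least value of $\max(|\alpha|,|w|)$ over all $0\neq\alpha\in\cO$ and $w\in L^*$ with $\alpha tv_0\equiv w\pmod{qL^*}$. We first prove that
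\begin{equation}\label{eq:decay}
|K_n(t)|\le C\bigl(q^{-d/2}+H_n(t)^{-d}\bigr).
\end{equation}
We may assume that $t\in\Gamma$. Put $f(x):=\Theta_x(\varphi)$ and $f'(x):=\Theta'_x(\varphi')$, so that
$$|K_n(t)|^2=\avg_{x,y\in X_n}f(x+y)\overline{f(x)}\;\overline{f'(tx+ty)}f'(tx).$$
Fix representatives $y\in L_n$. As $f(x+y)=\Theta_x(\rho(y)\varphi)$, we can expand $f(x+y)\overline{f(x)}$ by \eqref{eq:fourier} as a sum over $\mu\in L^*$, and likewise expand the remaining factors as a sum over $\mu'\in L^*$. Averaging over $x$ leaves only the terms with $t\mu-\mu'\in L^*\cap L_n^*=a^nL^*$. For such a term, $v:=\bar a^n(\mu+y)$ and $v':=\bar a^n(\mu'+ty)$ form a point of the lattice
$$Z:=\{(v,v')\in L^*\times L^*\mid v'\equiv tv \pmod{qL^*}\},$$
and by \eqref{eq:lattices} this point determines $y,\mu,\mu'$. Hence
$$|K_n(t)|^2\le Cq^{-3d}\sum_{(v,v')\in Z}|\langle\rho(v/\bar a^n)\varphi,\varphi\rangle|\,|\langle\rho(v'/\bar a^n)\varphi',\varphi'\rangle| .$$
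Fix a small $\varepsilon>0$, depending only on $L$ and $v_0$, and let $Z_0$ be the set of points of $Z$ of norm at most $\varepsilon\sqrt q$. Tile $V_\R\times V_\R$ by cubes of diameter $\varepsilon\sqrt q$. Each cube contains at most $|Z_0|$ points of $Z$. Since $|\bar a^n|=\sqrt q$ and the matrix coefficients decrease rapidly, we get $|K_n(t)|^2\le Cq^{-3d}|Z_0|$.

Sort the points $(v,v')\in Z_0$ by the image of $v$ in $L^*/\cO v_0$. This group has rank $4d$, so there are at most $Cq^{2d}$ classes. A difference of two points in one class has the form $(\alpha v_0,w)$, where $w\equiv\alpha tv_0\pmod{qL^*}$ and $|\alpha v_0|,|w|\le2\varepsilon\sqrt q$. As $\varepsilon$ is small, $\alpha=0$ implies $w=0$. Also, for two such differences the vector $\alpha w'-\alpha'w\in qL^*$ is too short to be non-zero. So all the pairs $(\alpha,w)$ lie on a single $E$-line in $E\oplus V$, whose real span has dimension $2d$, and the non-zero ones have norm at least $H_n(t)$. By comparing volumes in this span, each class has at most $C(1+\sqrt q/H_n(t))^{2d}$ points. Thus $|K_n(t)|^2\le Cq^{-d}(1+\sqrt q/H_n(t))^{2d}$, which gives \eqref{eq:decay}.

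Next we prove that
\begin{equation}\label{eq:count}
|J_n(R)|\le CR^4 .
\end{equation}
Put $s:=r_1$. Since $N$ is odd, the binomial theorem shows that for every integer $k\ge1$
\begin{equation}\label{eq:binom}
g^{sk}-1=k(g^s-1)u_k,\quad\text{where $u_k$ is a unit of }\Z_N[g].
\end{equation}
In particular, $r_n\le sN^n$. Let $n_1\ge1$ be the least integer such that all non-zero vectors of $N^{n_1}L^*$ have norm greater than $2R^2$. Then $r_{n_1}\le CR^2$, so we may assume that $n\ge n_1$.

Suppose that $0\le j'<j<r_n$ satisfy \eqref{eq:witness}, with pairs $(\alpha',w')$ and $(\alpha,w)$, and that $j\equiv j'\pmod{r_{n_1}}$. Then
$$\alpha'w-\alpha w'\equiv\alpha\alpha'\delta(g^j-g^{j'})v_0\pmod{qL^*}.$$
The right side vanishes modulo $N^{n_1}$, so $\alpha'w=\alpha w'$ by the choice of $n_1$. Hence the right side vanishes modulo $q$. By \eqref{eq:binom}, the non-zero vector $\frac{j-j'}{s}\alpha\alpha'(g^s-1)v_0$ lies in $qL^*$, and so $j-j'\ge q/(CR^2)$. Since $r_n\le sq$, each residue class modulo $r_{n_1}$ contains at most $CR^2$ elements of $J_n(R)$. This proves \eqref{eq:count}.

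By \eqref{eq:decay}, the sum in the lemma is at most
$$Cr_nq^{-d/2}+C\sum_{k\ge0}|J_n(2^{k+1}R)|\,(2^kR)^{-d}.$$
As $d\ge5$, the claim follows from \eqref{eq:count}.
\end{proof}

\section{Conjugacy separable lattices}\label{sec:lattice}

Let us say that $N$ is \emph{adapted} to $g$ if the only elements of $\GL(V)$ in the closure of $\langle g\rangle$ in $\GL(\Lambda\otimes\Z_N)$ are the powers of $g$. To find such $N$ we use the $\ell$-adic six exponentials theorem \cite{Ser}. It states that if $x_1,x_2\in\overline\Q_\ell$ and $y_1,y_2,y_3\in\overline\Q_\ell$ are two $\Q$-linearly independent families, and all the series $\exp(x_jy_k)$ converge, then one of these six numbers is transcendental.

\begin{lemma}\label{lem:adapted}
Let $1\neq g\in\Gamma$ be trivial modulo a prime $\ell\equiv1\pmod4$, and let $n_0$ be an integer not divisible by $\ell$. Then some product $N$ of distinct primes, which are congruent to $1$ modulo $4$ and do not divide $n_0$, is adapted to $g$.
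\end{lemma}

\begin{proof}
Let $\lambda\in\C$ be the eigenvalue of $g$ with $|\lambda|>1$. Choose automorphisms $\sigma_1,\sigma_2,\sigma_3$ of $\C$ with distinct restrictions to $F$, and put $\lambda_k:=\sigma_k(\lambda)$. These are eigenvalues of $g$, viewed as a $\Q$-linear map. For $j\ne k$, the number $\sigma_j^{-1}(\lambda_k)$ is an eigenvalue of an isometry of a definite Hermitian form, so it has absolute value $1$. Hence $\lambda_1,\lambda_2,\lambda_3$ are multiplicatively independent.

The closure of $\langle g\rangle$ in $\GL(\Lambda\otimes\Z_\ell)$ is $\{g^\kappa\mid\kappa\in\Z_\ell\}\cong\Z_\ell$. Suppose that $g^\kappa\in\GL(V)$, and fix an embedding $\overline\Q\to\overline\Q_\ell$. The numbers $\lambda_k$ and $\exp(\kappa\log\lambda_k)$ are all algebraic, so $\kappa\in\Q$. Therefore $g^\kappa$ is a unit of the maximal order of the semisimple algebra $E[g]$. By Dirichlet's unit theorem, the elements $g^\kappa\in\GL(V)$ form a finitely generated group. It embeds in $\Q$, so it is generated by one element $g_1$, and $g=g_1^k$ for some $k\ge1$.

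It now suffices to find $N$ of the required form, divisible by $\ell$, such that $g_1\in\GL(\Lambda\otimes\Z_N)$ and $k$ divides the order of $g_1$ modulo $N$. Indeed, $g_1^j$ can then be congruent to a power of $g$ only when $k\mid j$.

Let $p^f$ be a prime power dividing $k$, and let $\theta$ be the eigenvalue of $g_1$ with $|\theta|>1$. Let $E_s$ be obtained from $E(\theta)$ by adjoining the $p^s$-th roots of unity. Since $\theta$ is not a root of unity, Kummer theory shows that the cyclic extension $E_s(\theta^{1/p^s})/E_s$ has degree divisible by $p^f$ when $s$ is large. By Chebotarev's theorem, infinitely many primes of $E_s$ of absolute degree one are inert in this extension. Modulo almost any such prime, the order of $\theta$ is divisible by $p^f$, and the residue characteristic is congruent to $1$ modulo $4$ because $i\in E_s$. Choose one large residue characteristic of this kind for each $p^f$, all distinct, and let $N$ be their product with $\ell$.
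\end{proof}

\begin{prop}\label{prop:nonzero}
Let $L$, $N$ and $g$ be as in Section~\ref{sec:periods}, with $N$ adapted to $g$. If $0\ne\Theta\in\cT_L$ and $g\Theta=\Theta$, then
$$\liminf_{n\to\infty}\;r_n\avg_{x\in X_n}|P_g(\Theta_x)|^2>0 .$$
\end{prop}

\begin{proof}
We use \eqref{eq:moment} with $\delta=1$, $\Theta'=\Theta$ and $\varphi=\varphi'=b(g)$. Let $\sigma>0$ be the limit in Lemma~\ref{lem:cocycle}, and let $c_\mu$ be as in \eqref{eq:fourier}. Fix $R$ so that the bound in Lemma~\ref{lem:tail} is less than $c_0\sigma/4$.

There are finitely many pairs $(\alpha,w)$ with $|\alpha|,|w|\le R$. If one of them occurs in \eqref{eq:witness} for infinitely many $n$, then by compactness $\alpha tv_0=w$ for some $t$ in the closure of $\langle g\rangle$ in $\GL(\Lambda\otimes\Z_N)$. This $t$ sends the basis $v_0,gv_0,g^2v_0$ into $V$, so $t=g^\nu$ for some $\nu\in\Z$. For this pair, \eqref{eq:witness} says that $g^{j-\nu}-1$ vanishes modulo $q$ on $\cO[g]\alpha v_0$, which is a fixed subgroup of finite index in $L^*$.

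Consequently, if $k$ is large enough, the following holds for all large $n$. Let $I_n$ be the group of those powers of $g$ modulo $q$ that are trivial modulo $N^{n-k}$. Then every $g^j$ with $j\in J_n(R)$ is congruent modulo $q$ to one of the elements
\begin{equation}\label{eq:main_terms}
g^\nu t,\qquad |\nu|\le k,\ t\in I_n .
\end{equation}
These elements are distinct for large $n$, and $|I_n|\le N^k$. The cocycle identity gives
$$\Sigma_k:=\sum_{|\nu|\le k}\langle\omega(g^\nu)\varphi,\varphi\rangle=\|b(g^{k+1})\|^2-\|b(g^k)\|^2 ,$$
so we can choose our $k$ to satisfy $\Sigma_k\ge\sigma/2$ as well.

Let us evaluate $K_n(g^\nu t)$. Put $\varphi_\nu:=\omega(g^{-\nu})\varphi$, so that $\Theta_{g^\nu tx}(\varphi)=\Theta_{tx}(\varphi_\nu)$. On a coset $x_0+N^kX_n$, the element $tx-x\in X_n$ is constant. It is represented by some $y\in N^{n-k}L_n\subset N^{-k}a^nL$, and we take $y=0$ if $tx_0=x_0$. By \eqref{eq:fourier} and \eqref{eq:lattices}, the average of $\Theta_x(\varphi)\overline{\Theta_{tx}(\varphi_\nu)}$ over this coset equals
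$$\sum_{\mu\in L^*\cap N^{-k}a^nL^*}c_\mu\,\e(\psi(\mu,x_0))\,\langle\rho(\mu)\varphi,\rho(y)\varphi_\nu\rangle .$$
Here $\mu-y$ lies in $N^{-k}a^nL^*$, and the least norm of a non-zero vector in this lattice tends to infinity with $n$. So the terms with $\mu\ne y$ contribute $o(1)$, uniformly in $t$ and $x_0$. A term with $\mu=y$ occurs only if $y\in L^*\cap L_n=a^nL$, that is, only if $tx_0=x_0$. Writing ${\rm fix}(t)$ for the proportion of points of $X_n$ fixed by $t$, we obtain
$$K_n(g^\nu t)=c_0\,{\rm fix}(t)\,\langle\omega(g^\nu)\varphi,\varphi\rangle+o(1).$$
Hence the elements \eqref{eq:main_terms} contribute $c_0\Sigma_k\sum_{t\in I_n}{\rm fix}(t)+o(1)$ to \eqref{eq:moment}. The main term is at least $c_0\sigma/2$, since ${\rm fix}(1)=1$. For large $n$, all the other elements together contribute at most $c_0\sigma/4$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
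Let $g,h\in\Gamma$ and $h=\delta g\delta^{-1}$ with $\delta\in\wh\Gamma$. As $\Gamma$ is residually finite, we may assume that $g\ne1$. Put $L:=2M\Lambda$. Roots are unique in a torsion-free hyperbolic group, so we are free to raise $g$ and $h$ to the same positive power. We may thus assume that $g$ acts trivially on $\cT_L$ and, by Lemma~\ref{lem:adapted}, that there is an integer $N$, as in Section~\ref{sec:periods}, which is adapted to $g$. By Lemma~\ref{lem:period},
\begin{equation}\label{eq:equal}
P_h\bigl((\delta\Theta)_{\delta x}\bigr)=P_g(\Theta_x)\quad\text{for all }\Theta\in\cT_L,\ n\ge1,\ x\in X_n .
\end{equation}

We first find a conjugator in $\SU(V)$. Take $\Theta\ne0$ and $\Theta':=\delta\Theta$. By \eqref{eq:equal} and Proposition~\ref{prop:nonzero}, the sum \eqref{eq:moment} does not tend to zero. So, by Lemma~\ref{lem:tail}, there is $R$ such that $J_n(R)\neq\emptyset$ for infinitely many $n$. By compactness, there are $0\neq\alpha\in\cO$, $w\in L^*$ and $t$ in the closure of $\langle g\rangle$ in $\wh\Gamma$ such that $\alpha\delta tv_0=w$ in $L^*\otimes\Z_N$. Replace $\delta$ with $\delta t$. It still conjugates $g$ to $h$, so \eqref{eq:equal} remains true. Now $\delta g^jv_0=h^jw/\alpha$ for $j=0,1,2$. Hence $\delta$ acts on $\Lambda\otimes\Z_N$ as an element $\gamma\in\SU(V)$, and $\gamma g\gamma^{-1}=h$.

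It remains to show that $\gamma\in\Gamma$. There is a positive integer $l$, coprime to $N$, such that $L':=lL$ satisfies $\gamma L'\subset L$. Given any $\Theta\in\cT_L$, put $\Theta'':=\gamma^{-1}\delta\Theta$. Both $\Theta$ and $\Theta''$ lie in $\cT_{L'}$ and are fixed by $g$. If $x\in(a/\bar a)^nL'$, then $\gamma x\in L_n$, and its image in $X_n$ is $\delta x$. By Lemma~\ref{lem:period} and \eqref{eq:equal},
$$P_g(\Theta''_x)=P_h\bigl((\delta\Theta)_{\gamma x}\bigr)=P_g(\Theta_x).$$
Proposition~\ref{prop:nonzero}, applied to $L'$ and $\Theta''-\Theta$, shows that $\Theta''=\Theta$. Thus $\gamma$ and $\delta$ agree on $\cT_L$.

Choose $\gamma_0\in\Gamma$ that also agrees with $\delta$ on $\cT_L$, so that $\gamma_1:=\gamma_0^{-1}\gamma$ fixes $\cT_L$ pointwise. The operators $\rho(v)$, $v\in L^*$, preserve $\cT_L$, whence $\Theta_{\gamma_1v}=\gamma_1(\Theta_v)=\Theta_v$ for all $\Theta\in\cT_L$. So $\rho(\gamma_1v-v)$ acts on $\cT_L$ as a scalar, and in particular it commutes there with $\rho(L^*)$. This means that $\gamma_1v-v\in L^{**}=2M\Lambda$ for every $v\in L^*$. Therefore $\gamma_1\in\Gamma$, and $\gamma\in\Gamma$.
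\end{proof}

\section{Conjugacy separable graph wreath products}\label{sec:wreath}

We call a simplicial graph $\cG$ \emph{admissible} for $\Gamma$ if
\begin{itemize}
\item its vertices are pairwise linearly independent positive vectors of $\Lambda$;
\item it is $\Gamma$-invariant, and $\Gamma\backslash\cG$ is a path with three vertices and two edges;
\item it has no cycles of length $4$.
\end{itemize}
Such a graph is bipartite, so its girth is at least $6$. Fix an admissible graph $\cG$ and a prime $p$. Let $W$ be the group with one generator $t_w$ for each vertex $w$, subject to the relations $t_w^p=1$, and $[t_w,t_{w'}]=1$ whenever $w$ and $w'$ are adjacent. The \emph{graph wreath product} is
$$G:=W\rtimes\Gamma,\qquad \gamma t_w\gamma^{-1}=t_{\gamma w}.$$

\begin{prop}\label{prop:hyp}
The group $G$ is hyperbolic. If $u,v$ are distinct non-adjacent vertices without a common neighbour, then the centralizer of $(t_ut_v)^k$ is contained in $\langle t_u,t_v\rangle\Gamma$ for every $k\ge1$.
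\end{prop}

\begin{proof}
Let $\cX$ be the Davis complex of $W$, which is a simply connected square complex \cite{Dav}. Its vertices of \emph{type} $j\in\{0,1,2\}$ are the cosets of the subgroups generated by $j$ pairwise adjacent generators. Its squares are the $W$-translates of those with vertices $\{1\}$, $\langle t_w\rangle$, $\langle t_w,t_{w'}\rangle$, $\langle t_{w'}\rangle$, where $w,w'$ are adjacent. The link of a vertex of type $0$ is $\cG$, and the other links are complete bipartite graphs. Make each square a hyperbolic quadrilateral, symmetric about the diagonal through its vertex of type $0$, with angle $\pi/3$ at that vertex and three right angles. By the link condition \cite[II.5]{BH}, $\cX$ is ${\rm CAT}(-1)$.

The group $G$ acts on $\cX$ preserving types, and two adjacent squares form a strict fundamental domain. Let $\Gamma_w$ denote the stabilizer of $w$ in $\Gamma$. It acts cocompactly on $D_w$, so it is hyperbolic and quasiconvex in $\Gamma$. By Lemma~\ref{lem:two}, $\Gamma_w\cap\Gamma_{w'}=\{1\}$ for $w\ne w'$. Hence the only cells with infinite stabilizers are vertices of type $0$, vertices of type $1$, and the edges between them. Their stabilizers are conjugate to $\Gamma$, $\Gamma_w\times\langle t_w\rangle$ and $\Gamma_w$ respectively. The fixed set of an infinite subgroup is a connected union of such cells, and it contains at most one edge at each vertex of type $0$. So it lies in the star of a vertex of type $1$. After cutting the squares along their diagonals of symmetry, we can apply Theorem~\ref{thm:martin} to conclude that $G$ is hyperbolic.

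Put $x:=t_ut_v$, and consider the $\langle x\rangle$-invariant edge path through
$$\dots,\ \{1\},\ \langle t_u\rangle,\ \{t_u\},\ t_u\langle t_v\rangle,\ \{x\},\ \dots$$
Its angles at vertices of type $1$ equal $\pi$. Its angles at vertices of type $0$ are at least $\pi$, because $u$ and $v$ are at distance at least $3$ in $\cG$. So it is a geodesic, and it is the unique axis of $x^k$. Any element commuting with $x^k$ therefore sends the vertex $\{1\}$, whose stabilizer is $\Gamma$, to a vertex $\{y\}$ with $y\in\langle t_u,t_v\rangle$.
\end{proof}

In the rest of this section, $\Delta$ ranges over the finite index normal subgroups of $\Gamma$. Let $\cG_\Delta$ be the finite simplicial graph whose vertices are the $\Delta$-orbits of vertices of $\cG$, two orbits being adjacent if they contain adjacent vertices. By a \emph{tuple} we mean $(w_1,\dots,w_n;\gamma)$, where $n\ge0$, the $w_j$ are vertices of $\cG$ and $\gamma\in\Gamma$. The group $\Gamma$ acts on tuples by translating the vertices and conjugating $\gamma$. Tuples for $(\cG_\Delta,\Gamma/\Delta)$ are defined in the same way.

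\begin{lemma}\label{lem:tuples}
{\rm (a)} Given a finite set of vertices of $\cG$, there is $\Delta_0$ such that, for all $\Delta\le\Delta_0$, the subgraph spanned by this set maps isomorphically onto an induced subgraph of $\cG_\Delta$.

{\rm (b)} If the images of two tuples lie in one $\Gamma/\Delta$-orbit for every $\Delta$, then the tuples lie in one $\Gamma$-orbit.
\end{lemma}

\begin{proof}
(a) Distinct vectors are distinct modulo some integer. Suppose that $w,w'$ become adjacent in every $\cG_\Delta$. By compactness, some $\delta\in\wh\Gamma$ sends the ends of an edge of $\cG$ to $w,w'$ in $\Lambda\otimes\wh\Z$. By Lemma~\ref{lem:two}, $\delta$ is rational, so $w$ and $w'$ are adjacent in $\cG$.

(b) Let the tuples be $(w_1,\dots,w_n;\gamma)$ and $(w'_1,\dots,w'_n;\gamma')$. By compactness, there is $\delta\in\wh\Gamma$ with $\delta\gamma\delta^{-1}=\gamma'$ and $\delta w_j=w_j'$ for all $j$. Then also $\delta(\gamma w_j)=\gamma'w'_j$. If there are two distinct vertices among the $w_j$ and $\gamma w_j$, then $\delta$ is rational and we are done. If $n=0$, we apply Theorem~\ref{thm:lattice}.

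In the remaining case, all $w_j$ equal one vertex $w$ fixed by $\gamma$, and all $w'_j$ equal one vertex $w'$ fixed by $\gamma'$. If $\gamma=1$, then $\gamma'=1$, and the hypothesis for $\Delta=\Gamma$ gives the claim. If $\gamma\ne1$, Theorem~\ref{thm:lattice} provides $\delta_0\in\Gamma$ with $\delta_0\gamma\delta_0^{-1}=\gamma'$. The non-trivial element $\gamma'$ fixes both $\delta_0w$ and $w'$, so these vertices coincide.
\end{proof}

Call two tuples \emph{equivalent} if they are related by a sequence of the following moves and their inverses:
\begin{itemize}
\item[(M1)] interchange $w_j$ and $w_{j+1}$, provided that they are adjacent vertices;
\item[(M2)] replace $(w_1,\dots,w_n;\gamma)$ with $(w_2,\dots,w_n,\gamma w_1;\gamma)$;
\item[(M3)] apply an element of $\Gamma$.
\end{itemize}

\begin{lemma}\label{lem:finite}
Every equivalence class is a union of finitely many $\Gamma$-orbits.
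\end{lemma}

\begin{proof}
The move (M3) commutes with the others, so consider the tuples obtained from $(w_1,\dots,w_n;\gamma)$, $n\ge1$, by (M1), (M2) and their inverses. Define $w_k$ for all $k\in\Z$ by $w_{k+n}=\gamma w_k$. By induction on the number of moves, each of these tuples has the form $(w_{f(1)},\dots,w_{f(n)};\gamma)$, where $f$ is a permutation of $\Z$ such that $f(k+n)=f(k)+n$, and such that $w_{f(k)}$ and $w_{f(l)}$ are adjacent whenever $k<l$ and $f(k)>f(l)$.

Suppose that $1\le k,l\le n$ and $f(k)-f(l)>3n$. Put $w:=w_{f(k)}$ and $w':=w_{f(l)}$. Then $w$ is adjacent to $\gamma w'$, $\gamma^2w'$ and $\gamma^3w'$. So both $w$ and $\gamma w$ are adjacent to both $\gamma^2w'$ and $\gamma^3w'$. As $\cG$ has no $4$-cycles, $\gamma$ fixes $w$ or $w'$.

Hence the indices $f(k)$ of the entries not fixed by $\gamma$ lie in an interval of length $3n$. After applying a power of $\gamma$, we may assume that they lie in $[1,4n]$. The entries fixed by $\gamma$ are among $w_1,\dots,w_n$. This leaves finitely many tuples.
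\end{proof}

\begin{prop}\label{prop:cs}
The group $G$ is conjugacy separable.
\end{prop}

\begin{proof}
As in the Magnus expansion, put $s_w:=t_w-1$ in the group algebra $\cA:=\mathbb F_p[G]$. The defining relations of $W$ become $s_w^p=0$, and $s_ws_{w'}=s_{w'}s_w$ for adjacent $w,w'$. So $\cA$ is graded, with $\Gamma$ in degree $0$ and each $s_w$ in degree $1$. It is spanned by the products $s_{w_1}\cdots s_{w_n}\gamma$, which are indexed by tuples.

Let $[\cA,\cA]$ be the linear span of all $yz-zy$, where $y,z\in\cA$. It is enough to let $y$ range over the generators of $\cA$, and $z$ over the above products. The resulting relations in $\cA/[\cA,\cA]$ are the moves (M2) and (M3). Call an equivalence class \emph{degenerate} if one of its tuples has $p$ equal consecutive vertices. Then the non-degenerate classes form a basis of $\cA/[\cA,\cA]$. All this applies equally to the group algebra $\cA_\Delta$ of the graph wreath product built from $\cG_\Delta$ and $\Gamma/\Delta$, which is a quotient of $G$.

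We claim that every non-zero element of $\cA/[\cA,\cA]$ has non-zero image in some $\cA_\Delta/[\cA_\Delta,\cA_\Delta]$. Let $\cC$ be a non-degenerate class. By Lemmas \ref{lem:finite} and \ref{lem:tuples}(a), for all sufficiently small $\Delta$ the map $\cG\to\cG_\Delta$ creates no new equalities or adjacencies among the entries of any one tuple in $\cC$. So every move applied to the image of such a tuple can be lifted. Hence the image of $\cC$ is a whole equivalence class, and it is non-degenerate. If $\cC'\ne\cC$ is another non-degenerate class, then, by Lemmas \ref{lem:finite} and \ref{lem:tuples}(b), the images of $\cC$ and $\cC'$ are disjoint for all sufficiently small $\Delta$. Thus any finite set of basis elements maps injectively to a set of basis elements for a suitable $\Delta$, which proves the claim.

Now let $y,y'\in G$ be non-conjugate. The conjugacy classes of $G$ also form a basis of $\cA/[\cA,\cA]$, so $y-y'\notin[\cA,\cA]$. Choose $\Delta$ so that the image of $y-y'$ is not in $[\cA_\Delta,\cA_\Delta]$. This subspace is graded. So if $\mathcal B$ is the quotient of $\cA_\Delta$ by all homogeneous components of sufficiently high degree, the image of $y-y'$ is not in $[\mathcal B,\mathcal B]$. Therefore the images of $y$ and $y'$ are not conjugate in the group of units of the finite ring $\mathcal B$.
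\end{proof}

\section{Galois conjugates of a triangle}\label{sec:galois}

Choose a basis of $V$ consisting of $\beta$-negative vectors, and let $o_1,o_2,o_3\in\B$ be the corresponding points. There are linearly independent positive vectors $u,z,v\in\Lambda$ with
$$o_1,o_2\in D_u,\qquad o_2,o_3\in D_z,\qquad o_3,o_1\in D_v .$$
For $w\in\{u,z,v\}$, let $A_w$ be the stabilizer of $w$ in $\Gamma(3)$, and let $\overline{A_w}$ be its closure in $\wh{\Gamma(3)}$.

We will use Faltings' isogeny theorem \cite[Ch.~VI]{FW}: if $A,A'$ are abelian varieties over a finitely generated field $k$ of characteristic zero, then every Galois-equivariant homomorphism between their $\ell$-adic Tate modules lies in ${\rm Hom}_k(A,A')\otimes\Z_\ell$. The argument below is related to Grothendieck's observation that distinct rational points of a hyperbolic curve cannot be joined by a Galois-invariant \'etale path.

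\begin{prop}\label{prop:triangle}
There are elements $a_w\in\overline{A_w}$, $w\in\{u,z,v\}$, such that $a_ua_za_v=1$ and $a_z$ is not rational.
\end{prop}

\begin{proof}
The quotient $Y:=\Gamma(3)\backslash\B$ is a smooth projective surface, each $C_w:=A_w\backslash D_w$ is a smooth projective curve, and the natural maps $C_w\to Y$ are algebraic.

For $o\in\B$, let $\mathcal J_o$ be the complex structure on $V_\R=(\C^3)^d$ that acts as $-i$ on the line $o$ in the indefinite factor, and as $i$ on its orthogonal complement and on the other factors. The tori $(V_\R/\Lambda,\mathcal J_o)$ form a holomorphic family of abelian varieties, polarized by $\psi$ up to sign \cite{Shi}. This family descends to $C_z$, where it is algebraic because $C_z$ is projective. Choose a finitely generated field $k\subset\C$ over which this abelian scheme, the maps $C_w\to Y$, and the images of the two marked points in each $C_w$ are all defined.

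Label a homotopy class of paths in $Y$, from the image of $o_j$ to that of $o_l$, by the element $\gamma\in\Gamma(3)$ such that its lift starting at $o_j$ ends at $\gamma o_l$. Concatenation of paths corresponds to multiplication of labels. Paths in $C_w$ between the marked points are labelled by $A_w$ in the same way. By the comparison theorems of \cite{SGA}, \'etale paths over $\bar k$ between these points are labelled by $\wh{\Gamma(3)}$ and $\wh{A_w}$ respectively. The group ${\rm Gal}(\bar k/k)$ acts on \'etale paths between $k$-points, compatibly with concatenation and with the maps $C_w\to Y$.

The three sides of the triangle $o_1o_2o_3$ give paths in $C_u$, $C_z$, $C_v$, each labelled by $1$, whose concatenation in $Y$ is trivial. Applying $\sigma\in{\rm Gal}(\bar k/k)$ to them, we obtain labels $a_w(\sigma)\in\overline{A_w}$ with $a_u(\sigma)a_z(\sigma)a_v(\sigma)=1$.

Suppose that $a_z(\sigma)$ is rational for every $\sigma$. The full Tate modules of the fibres over $o_2$ and $o_3$ are both identified with $\Lambda\otimes\wh\Z$; let $\pi_2$ and $\pi_3$ be the two Galois representations on it. Transport along a path with label $\gamma$ is the map $\gamma^{-1}$. The torsion subschemes of the family are \'etale covers of $C_z$ defined over $k$, so transport is compatible with the Galois action. Thus $a_z(\sigma)^{-1}$ acts on $\Lambda\otimes\wh\Z$ as $\pi_3(\sigma)\pi_2(\sigma)^{-1}$.

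By our assumption, this map takes countably many values. Its fibres are the cosets of the closed subgroup $\{\sigma\mid\pi_2(\sigma)=\pi_3(\sigma)\}$, so this subgroup is open by Baire's theorem. Hence the identity of $\Lambda\otimes\Z_\ell$ is equivariant over a finite extension of $k$. By Faltings' theorem, it is a $\Z_\ell$-linear combination of endomorphisms of the abelian group $\Lambda$ that intertwine $\mathcal J_{o_2}$ and $\mathcal J_{o_3}$. Being defined over $\Q$, it is also a $\Q$-linear combination of them. So $\mathcal J_{o_2}=\mathcal J_{o_3}$, which contradicts $o_2\ne o_3$.
\end{proof}

\begin{prop}\label{prop:graph}
There exist $M\ge3$ and an admissible graph $\cG$ for $\Gamma=\Gamma(M)$, with three vertex orbits $\Gamma u$, $\Gamma z_1$, $\Gamma v$, such that
\begin{itemize}
\item[(i)] $u$ and $v$ are not adjacent and have no common neighbour;
\item[(ii)] for every prime $p$, some conjugate $\tau$ of $t_{z_1}$ in the profinite completion of $G=W\rtimes\Gamma$ commutes with both $t_u$ and $t_v$.
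\end{itemize}
\end{prop}

\begin{proof}
Let $a_u,a_z,a_v$ be given by Proposition~\ref{prop:triangle}. The disc $D_z$ meets each of $D_u$ and $D_v$ transversally in one point. Let $\theta>0$ be a lower bound for the angles between their tangent vectors at these points. Since $\B$ is ${\rm CAT}(-1)$, the local-to-global principle gives $R>0$ with the following properties. No geodesic quadrilateral has all sides of length at least $R$ and all angles at least $\theta$. Two geodesic rays leaving the ends of a segment of length at least $R$, at angles at least $\theta$ to it, do not meet.

Choose a multiple $M$ of $3$ so that
\begin{itemize}
\item[(1)] $u\wedge z$, $v\wedge z$ and $u\wedge v$ are non-zero modulo $M$;
\item[(2)] non-trivial elements of $\Gamma:=\Gamma(M)$ move every point of $\B$ by at least $R$;
\item[(3)] if $\gamma\in\Gamma(3)$ and $\gamma\equiv a_z\pmod M$, then ${\rm dist}(o_2,\gamma o_3)\ge R$.
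\end{itemize}
Any sufficiently divisible $M$ will do. Indeed, (2) requires $\Gamma$ to avoid finitely many non-trivial conjugacy classes of $\Gamma(3)$. For (3), only finitely many $\gamma\in\Gamma(3)$ satisfy ${\rm dist}(o_2,\gamma o_3)<R$, and none of them acts on $\Lambda\otimes\wh\Z$ as $a_z$ does.

Choose $b_w\in A_w$ with $b_w\equiv a_w\pmod M$, and put
$$z_1:=b_uz,\qquad z_2:=b_v^{-1}z,\qquad \gamma_0:=b_ub_zb_v .$$
Then $\gamma_0\in\Gamma$ and $\gamma_0z_2=z_1$. Let $\cG$ be the union of all $\Gamma$-translates of the edges $\{u,z_1\}=b_u\{u,z\}$ and $\{v,z_2\}=b_v^{-1}\{v,z\}$. By (1), vectors taken from two different sets among $\Gamma u$, $\Gamma z_1$, $\Gamma v$ are linearly independent. If $w$ is a vertex, $\gamma\in\Gamma$ and $\gamma w=\zeta w$, then $\zeta\in\cO$ and $\zeta\bar\zeta=1$. So $\zeta$ is a root of unity, and hence $\zeta=1$. Thus $\cG$ satisfies the first two conditions of admissibility.

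For every edge $\{w,w'\}$, the discs $D_w$ and $D_{w'}$ cross in one point, with all angles at least $\theta$. The crossing points of two distinct edges are at distance at least $R$. For edges in one orbit this follows from (2). For edges in different orbits, the distance has the form
$${\rm dist}(b_uo_2,\gamma b_v^{-1}o_3)={\rm dist}(o_2,b_u^{-1}\gamma b_v^{-1}o_3),\qquad\gamma\in\Gamma,$$
and (3) applies, because $b_u^{-1}\gamma b_v^{-1}\equiv a_z\pmod M$.

A $4$-cycle in $\cG$ would now give a quadrilateral of the excluded kind, so $\cG$ is admissible. The vertices $u$ and $v$ are not adjacent by construction. If they had a common neighbour $w$, we could join the two crossing points in $D_w$ by a segment, and draw rays from its ends, inside $D_u$ and $D_v$, that both contain $o_1$. This is also excluded, which proves (i).

For (ii), put $\delta_1:=a_ub_u^{-1}$ and $\delta_2:=a_v^{-1}b_v$. These elements of $\wh\Gamma$ lie in the closures of $\Gamma_u$ and $\Gamma_v$ respectively. So $\delta_1$ commutes with $t_u$ in $\wh G$, and $\delta_2$ commutes with $t_v$. It follows that $\tau:=\delta_1t_{z_1}\delta_1^{-1}$ commutes with $t_u$, and $\tau':=\delta_2t_{z_2}\delta_2^{-1}$ commutes with $t_v$. Since $a_va_u=a_z^{-1}$, we have
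$$\delta_2^{-1}\delta_1\gamma_0=b_v^{-1}(a_z^{-1}b_z)b_v .$$
This element lies in the closure of $\Gamma_{z_2}$, so it commutes with $t_{z_2}$. As $t_{z_1}=\gamma_0t_{z_2}\gamma_0^{-1}$, we conclude that $\tau=\tau'$.
\end{proof}

\section{Hyperbolic examples}\label{sec:examples}

The next lemma turns an extra element of a profinite centralizer into a failure of conjugacy separability. Part (a) is an instance of the centralizer criterion from \cite{Min-RAAG}.

\begin{lemma}\label{lem:fail}
Let $H$ be a group, let $\chi:H\to\Z/p\Z$ be a homomorphism, and let $x\in H$ satisfy $C_H(x^k)\le\ker\chi$ for all $k\ge1$. Suppose that $x$ commutes with some $\tau\in\wh H$ such that $\chi(\tau)=1$. Then
\begin{itemize}
\item[(a)] no finite index subgroup of $\ker\chi$ is conjugacy separable;
\item[(b)] the group $H^\sharp:=(\Z/p\Z)^2\rtimes H$, where $y\in H$ acts on a basis by $e_1\mapsto e_1+\chi(y)e_2$, $e_2\mapsto e_2$, is not conjugacy separable.
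\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $K\le\ker\chi$ have finite index. Choose $k\ge1$ so that all $H$-conjugates of $x^k$ lie in $K$, and choose $y\in H$ with $y\tau\in\wh K$. Then $\chi(y)=-1$, and $y\tau$ conjugates $x^k$ to $yx^ky^{-1}$ in $\wh K$. If these two elements were conjugate in $K$, we would have $y\in KC_H(x^k)\subseteq\ker\chi$, which is false.

(b) The element $\tau$ conjugates $(e_1,x)$ to $(e_1+e_2,x)$. A conjugator in $H^\sharp$ would project into $C_H(x)\le\ker\chi$. But $\chi(x)=0$, so every element of $H^\sharp$ that projects into $C_H(x)$ commutes with $(e_1,x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p$ be a prime divisor of $m$, and let $G$ and $\tau$ be given by Proposition~\ref{prop:graph}. By Propositions \ref{prop:hyp} and \ref{prop:cs}, $G$ is hyperbolic and conjugacy separable. Define $\chi:G\to\Z/p\Z$ by sending $t_w$ to $1$ for $w\in\Gamma z_1$, and sending $\Gamma$ and all the other $t_w$ to $0$. Put $x:=t_ut_v$. Then $\tau$ commutes with $x$ and $\chi(\tau)=1$, while
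$$C_G(x^k)\subseteq\langle t_u,t_v\rangle\Gamma\subseteq\ker\chi\quad\text{for all }k\ge1$$
by Proposition~\ref{prop:hyp}. So Lemma~\ref{lem:fail} applies to $G$.

Set $U_0:=G^\sharp\times\Z/(m/p)\Z$ and $T_0:=\langle e_2\rangle\times G$. Then $T_0$ is a conjugacy separable normal subgroup of index $m$ in $U_0$, and $U_0$ is hyperbolic. Let $U:=U_0*\Z$, and let $T$ be the preimage of $T_0$ under the retraction $U\to U_0$ that kills $\Z$. The group $U$ is hyperbolic, and $T\lhd U$ has index $m$. By the Kurosh subgroup theorem, $T=T_0*F_m$, where $F_m$ is free of rank $m$. Hence $T$ is conjugacy separable. On the other hand, $U$ retracts onto $G^\sharp$, so it is not conjugacy separable by Lemma~\ref{lem:fail}(b).

Finally, extend $\chi$ to $T$ by letting it vanish on $e_2$ and on $F_m$. We have $C_T(x^k)=\langle e_2\rangle\times C_G(x^k)$, so Lemma~\ref{lem:fail} applies to $T$ as well. Choose an epimorphism $\eta:T\to\Z/(m/p)\Z$ that kills $T_0$, and let $S:=\ker\chi\cap\ker\eta$. Then $S\lhd T$ has index $m$, and by Lemma~\ref{lem:fail}(a) no finite index subgroup of $S$ is conjugacy separable. Both $S$ and $T$ are hyperbolic, since they have finite index in $U$.
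\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture} (with an appendix by I. Agol, D. Groves and J. Manning), Doc. Math. 18 (2013).

\bibitem{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CZ} S. Chagas, P. Zalesskii, \emph{Finite index subgroups of conjugacy separable groups}, Forum Math. 21 (2009).

\bibitem{CM} D. Collins, C. Miller III, \emph{The conjugacy problem and subgroups of finite index}, Proc. London Math. Soc. 34 (1977).

\bibitem{Dav} M. Davis, \emph{Buildings are ${\rm CAT}(0)$}, in: Geometry and cohomology in group theory, Cambridge Univ. Press, 1998.

\bibitem{FW} G. Faltings, G. W\"ustholz et al., \emph{Rational points}, Vieweg, 1984.

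\bibitem{Fol} G. Folland, \emph{Harmonic analysis in phase space}, Princeton Univ. Press, 1989.

\bibitem{Gor} A. Goryaga, \emph{Example of a finite extension of an FAC-group that is not an FAC-group}, Sibirsk. Mat. Zh. 27 (1986).

\bibitem{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Igu} J. Igusa, \emph{Theta functions}, Springer, 1972.

\bibitem{KV} M. Kashiwara, M. Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. 44 (1978).

\bibitem{Kaz} D. Kazhdan, \emph{Some applications of the Weil representation}, J. Analyse Math. 32 (1977).

\bibitem{KM} P. Kropholler, A. Martino, \emph{Graph-wreath products and finiteness conditions}, J. Pure Appl. Algebra 220 (2016).

\bibitem{Mar} A. Martin, \emph{Non-positively curved complexes of groups and boundaries}, Geom. Topol. 18 (2014).

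\bibitem{MM} A. Martino, A. Minasyan, \emph{Conjugacy in normal subgroups of hyperbolic groups}, Forum Math. 24 (2012); arXiv:0906.1606.

\bibitem{Min-RAAG} A. Minasyan, \emph{Hereditary conjugacy separability of right angled Artin groups and its applications}, Groups Geom. Dyn. 6 (2012); arXiv:0905.1282.

\bibitem{Min-fibre} A. Minasyan, \emph{On conjugacy separability of fibre products}, Proc. London Math. Soc. 115 (2017); arXiv:1608.03482.

\bibitem{MZ} A. Minasyan, P. Zalesskii, \emph{Virtually compact special hyperbolic groups are conjugacy separable}, Comment. Math. Helv. 91 (2016); arXiv:1504.00613.

\bibitem{Nee} A. Needham, \emph{Residual finiteness of graph wreath products}, arXiv:2509.11170.

\bibitem{OAI} OpenAI, \emph{A torsion-free hyperbolic group that is not residually finite}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Rem} V. Remeslennikov, \emph{Finite approximability of groups with respect to conjugacy}, Sibirsk. Mat. Zh. 12 (1971).

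\bibitem{Roh} D. Rohrlich, \emph{On $L$-functions of elliptic curves and anticyclotomic towers}, Invent. Math. 75 (1984).

\bibitem{Ser} J.-P. Serre, \emph{D\'ependance d'exponentielles $p$-adiques}, S\'eminaire Delange--Pisot--Poitou 7 (1965/66).

\bibitem{Shi} G. Shimura, \emph{On analytic families of polarized abelian varieties and automorphic functions}, Ann. of Math. 78 (1963).

\bibitem{Ste} P. Stebe, \emph{A residual property of certain groups}, Proc. Amer. Math. Soc. 26 (1970).

\end{thebibliography}

\end{document}
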